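# Sharp stability rate and rank concentration property of nuclear norm estimators in matrix completion

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study how much nuclear norm minimization amplifies noise when an $n\times n$ matrix of rank $r$ and incoherence $\mu$ is completed from entries sampled with probability $p$. For arbitrary noise, the bound of Candès and Plan loses a factor $\sqrt n$. We prove that the loss is at most of order $(np)^{1/4}$ when $np\gtrsim\mu^2r^2+\mu r\log n$, and that this order is attained for $\log^4 n\lesssim np\le\sqrt n$. For Gaussian noise and $np\gtrsim(\mu r+\log n)^2$, we prove that the matrix Lasso loses only a constant factor, whatever the condition number and the noise level.

## 1. Introduction

Nuclear norm minimization is the standard convex method for completing a low rank matrix, first analysed in this setting by Candès and Recht [4]. Let the target be an $n\times n$ matrix of rank $r$ and incoherence $\mu$, and let each entry be observed with probability $p$. Without noise, the method is exact as soon as $np\gtrsim\mu r\log^2n$ (Chen [6]; see also Ding and Chen [8]). With noise, its behaviour is less well understood.

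Suppose first that the noise is arbitrary, with Frobenius norm at most $\delta$ on the sample. No estimator can guarantee an error of smaller order than $\delta/\sqrt p$. Candès and Plan [3] proved the bound $C\sqrt n\,\delta/\sqrt p$, which raises the question of whether the factor $\sqrt n$ is real. Krahmer and Stöger [14] constructed feasible matrices whose nuclear norm is at most that of the target and whose error does carry such a dimensional factor. The usual proofs use only these two properties, so they cannot remove it. However, these matrices are not shown to be minimizers. To our knowledge, the stability of the minimizer itself has remained undetermined.

For random noise, Koltchinskii, Lounici and Tsybakov [13], Negahban and Wainwright [17] and Klopp [12] treat modified estimators, with bounds that do not vanish with the noise. Chen, Chi, Fan, Ma and Yan [7] obtain an error proportional to the noise for the unmodified matrix Lasso. They need all the non-zero singular values to lie well above the noise, and both their sample size and their error grow with the condition number.

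We address both problems. Our starting point is the argument by which Lounici [16] bounds the sup-norm error of all Lasso and Dantzig solutions. He reads the optimality condition one coordinate at a time, and bounds the interference of the other coordinates by the coherence times a global norm of the error. We do the same for each row and column of a matrix. This shows that a minimizer cannot hide a spiky error away from the sample. It reduces $\sqrt n$ to $(np)^{1/4}$, and an explicit construction shows that this order is exact. For Gaussian noise we combine the same coherence mechanism with a leave-one-out argument.

Section 2 contains the model and the results for arbitrary noise. Section 3 deals with Gaussian noise. The proofs are in Section 4.

## 2. Model and Results

We write $\|B\|$, $\|B\|_F$ and $\|B\|_*$ for the operator, Frobenius and nuclear norms, and $|\cdot|$ for the Euclidean norm. The $i$th row of $B$, viewed as a column vector, is $B_i$. We set $\|B\|_{2,\infty}=\max_i|B_i|$ and $\|B\|_\infty=\max_{i,j}|B_{ij}|$. The entrywise product is denoted by $\circ$. The letters $C,c$ and the signs $\lesssim,\asymp$ refer to positive absolute constants.

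For $\Omega\subset\{1,\dots,n\}^2$, let $B_\Omega$ be the matrix equal to $B$ on $\Omega$ and to zero elsewhere. We observe
$$Y=(M+W)_\Omega, \tag{1}$$
where $M\in\mathbb R^{n\times n}$ has rank $r\ge1$ and $W$ is the noise. The estimator of [3] and the matrix Lasso solve respectively
$$\min_X\|X\|_*\ \text{ subject to }\ \|X_\Omega-Y\|_F\le\delta, \tag{2}$$
and
$$\min_X\ \tfrac12\|X_\Omega-Y\|_F^2+\lambda\|X\|_*, \tag{3}$$
where $\delta\ge0$ and $\lambda>0$.

Call $X$ a *minimal completion* if $\|X\|_*\le\|X'\|_*$ whenever $X'_\Omega=X_\Omega$. Every solution of (2) or (3) is a minimal completion. So is every matrix Dantzig selector, defined by putting the operator norm in the constraint of (2).

Let $U,V\in\mathbb R^{n\times r}$ be orthonormal bases of the column and row spaces of $M$.

**Assumption 1.** *We have $\max(\|U\|_{2,\infty}^2,\|V\|_{2,\infty}^2)\le\gamma\triangleq\mu r/n$.*

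Let $\mathbf 1$ be the $n\times n$ matrix of ones, let $p\in(0,1]$, and set $\xi=p^{-1}\mathbf 1_\Omega-\mathbf 1$. The next assumption is deterministic. It plays the role of mutual coherence.

**Assumption 2.** *With $c_0=10^{-5}$,*
$$\gamma\|\xi\|\le c_0,\qquad \max_i\Big\|\sum_j\xi_{ij}V_jV_j^T\Big\|\le c_0,\qquad \max_j\Big\|\sum_i\xi_{ij}U_iU_i^T\Big\|\le c_0 .$$

Bhojanapalli and Jain [2] proved exact recovery without noise under conditions of this type.

**Theorem 1.** *Under Assumptions 1 and 2, every minimal completion $X$ satisfies*
$$\|X-M\|_F\le30\big(p^{-1}+\|\xi\|\big)^{1/2}\,\|(X-M)_\Omega\|_F .$$

There is no condition on the singular values of $M$ or on the rank of $X$. We now specialize to random sampling.

**Assumption 3.** *The pairs $(i,j)$ belong to $\Omega$ independently with probability $p$.*

**Corollary 1.** *Let Assumptions 1 and 3 hold with $np\ge C(\mu^2r^2+\mu r\log n)$. With probability at least $1-n^{-5}$, simultaneously for all $W$, all $\delta\ge0$ and all solutions $\hat X$ of (2),*
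$$\|\hat X-M\|_F\le C(np)^{1/4}\,\frac{\delta+\|W_\Omega\|_F}{\sqrt p}.$$

The noise may depend on $\Omega$. For $\|W_\Omega\|_F\le\delta$, the corollary replaces the factor $\sqrt n$ of [3] by $(np)^{1/4}$. If $\mu r$ is bounded and $np\asymp\log n$, this factor is $(\log n)^{1/4}$.

One may also take $\delta=0$ without knowing the noise level. If $W$ is fixed and $np\asymp\mu^2r^2+\mu r\log n$, Markov's inequality gives an error of at most $C(\mu^2r^2+\mu r\log n)^{1/4}\|W\|_F$ with probability $0.9$. For bounded $\mu$, the algorithm of Kelner, Li, Liu, Sidford and Tian [10] loses about $r^{3/2}$ in this setting, against $r^{1/2}$ here, up to logarithms.

The next theorem shows that the exponent $1/4$ belongs to the estimator and not to the proof.

**Theorem 2.** *Let Assumption 3 hold with $C\log^4n\le np\le\sqrt n$. Let $M=uu^T$, where the unit vector $u$ is constant on the first $\lfloor n/2\rfloor$ coordinates and zero elsewhere, so that $r=1$ and $\mu\le3$. With probability at least $1-n^{-5}$, for every sufficiently small $\delta>0$ there is a noise with $\|W_\Omega\|_F\le\delta$ for which all solutions of (2) satisfy*
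$$\|\hat X-M\|_F\ge c\,(np)^{1/4}\,\frac{\delta}{\sqrt p}.$$

In this range, the worst-case amplification is therefore of order $(np)^{1/4}$, with no logarithmic gap. We do not claim that Corollary 1 is sharp for $np\gg\sqrt n$. Our results also do not cover $np\ll\mu^2r^2$.

## 3. Convergence rate and rank concentration under a Gaussian noise

The noise in Theorem 2 is tailored to $\Omega$. For independent Gaussian noise, the factor $(np)^{1/4}$ disappears.

**Assumption 4.** *The entries of $W$ are independent $\mathcal N(0,\sigma^2)$ variables, independent of $\Omega$.*

**Theorem 3.** *Let Assumptions 1, 3 and 4 hold with $np\ge C(\mu r+\log n)^2$. Take $\lambda>0$ such that $\lambda\ge C\sigma\sqrt{np}$. With probability at least $1-n^{-5}$, problem (3) has a unique solution $\hat X$, its rank is at most $r$, and*
$$\|\hat X-M\|\le\frac{2\lambda}{p},\qquad \|\hat X-M\|_F\le\frac{3\sqrt r\,\lambda}{p},\qquad \|\hat X-M\|_\infty\le C\,\frac{\mu r+\log n}{n}\cdot\frac\lambda p .$$
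*On the same event, $\hat X$ has rank exactly $r$ if the $r$th singular value of $M$ exceeds $2\lambda/p$.*

For $\lambda\asymp\sigma\sqrt{np}$, the Frobenius error is at most of order $\sigma\sqrt{nr/p}$. This is the rate of the oracle in [3], which knows the tangent space at $M$.

Let $s_r$ be the smallest non-zero singular value of $M$ and $\kappa$ its condition number. The general result of [7] requires
$$np\gtrsim\kappa^4\mu^2r^2\log^3n\qquad\text{and}\qquad \sigma\sqrt{n/p}\lesssim s_r\big/\sqrt{\kappa^4\mu r\log n},$$
and its error bounds carry further powers of $\kappa$. Theorem 3 removes $\kappa$ everywhere and drops the second condition. When $\kappa$, $\mu$ and $r$ are bounded and both conditions hold, the entrywise bound of [7] is better than ours by a factor $\sqrt{\log n}$. The guarantee of Keshavan, Montanari and Oh [11] for a non-convex method also depends on $\kappa$ and requires a small noise.

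## 4. Proofs

The concentration inequalities that we use are collected in Lemma 5, at the end of this section. We also need the following known inequality (cf. [2; 5]):
$$\big|\langle\xi,(AB^T)\circ(A'B'^T)\rangle\big|\le\|\xi\|\Big(\sum_i|A_i|^2|A_i'|^2\Big)^{1/2}\Big(\sum_j|B_j|^2|B_j'|^2\Big)^{1/2}. \tag{4}$$
It follows by writing the $(i,j)$ entry of the product as $\langle A_i\otimes A_i',B_j\otimes B_j'\rangle$.

The first two lemmas use the following notation. Let $X=\hat U\Sigma\hat V^T$ be a reduced singular value decomposition, with singular values $s_1\ge s_2\ge\dots>0$. Set $\Delta=X-M$, $P=UU^T$, $P_\perp=I-P$ and $Q_\perp=I-VV^T$. Define
$$L=P_\perp\hat U,\qquad R=Q_\perp\hat V,\qquad a_i=\sum_ls_lL_{il}^2,\qquad b_j=\sum_ls_lR_{jl}^2 .$$
Lemma 1 is the analogue of the coordinatewise inequality of [16].

**Lemma 1.** *Under Assumption 1, every minimal completion satisfies*
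$$\max(|a|,|b|)\le\|\Delta_\Omega\|_F+2\sqrt\gamma\,\|\Delta\|_F .$$

*Proof.* By optimality, the nuclear norm has a subgradient $G$ at $X$ that is supported on $\Omega$. It satisfies $\|G\|\le1$, $G\hat V=\hat U$ and $G^T\hat U=\hat V$ (see [19]).

Put $N=\Delta G^T$. Since $P_\perp\Delta=P_\perp X$,
$$L\Sigma L^T=P_\perp XG^TP_\perp=P_\perp NP_\perp=N-PN-P_\perp NP .$$
Consider the $i$th diagonal entry. The row $G_i$ is supported on the sample and has norm at most one, so $N_{ii}\le|(\Delta_\Omega)_i|$. Since $|Pe_i|\le\sqrt\gamma$, we get
$$0\le a_i\le|(\Delta_\Omega)_i|+\sqrt\gamma\,|Ne_i|+\sqrt\gamma\,|(P_\perp N)_i| .$$
Take the Euclidean norm over $i$ and use $\|N\|_F\le\|\Delta\|_F$. The bound on $b$ follows by transposition. □

**Lemma 2.** *Under Assumptions 1 and 2, every matrix $X$ satisfies*
$$0.73\,\|\Delta\|_F^2\le p^{-1}\|\Delta_\Omega\|_F^2+145\,\nu^2,\qquad\text{where }\ \nu^2=\|\xi\|\,(|a|^2+|b|^2).$$

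*Proof.* For any matrix $F$,
$$p^{-1}\|F_\Omega\|_F^2=\|F\|_F^2+\langle\xi,F\circ F\rangle. \tag{5}$$
We may thus assume that $\xi\ne0$. Put $\rho=\|\Delta\|_F$, and use the orthogonal decomposition
$$\Delta=UA^T+BV^T+Z,\qquad A=\Delta^TU,\quad B=P_\perp\Delta V,\quad Z=P_\perp\Delta Q_\perp=L\Sigma R^T .$$
Let $T=UA^T+BV^T$. Assumption 2, with (4) for the cross term, gives $|\langle\xi,T\circ T\rangle|\le2c_0\rho^2$. Inequality (4) also gives $|\langle\xi,Z\circ Z\rangle|\le\|\xi\||a||b|\le\nu^2/2$.

To bound $\langle\xi,(BV^T)\circ Z\rangle$, we cut each row of $L$ in two. Let $k_i\ge0$ be the largest index such that $\sum_{l\le k_i}L_{il}^2\le1/\|\xi\|$. Write $L=L'+L''$, where $L'$ keeps the entries with $l\le k_i$. If $k_i$ is not the last index, then $a_i\ge s_{k_i+1}/\|\xi\|$, and therefore
$$\sum_{l>k_i}s_l^2L_{il}^2\le s_{k_i+1}\,a_i\le\|\xi\|\,a_i^2 .$$
Hence $\|L''\Sigma\|_F\le\nu$.

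Since $\|R\Sigma\|_F=\|\Delta Q_\perp\|_F\le\rho$, inequality (4) applied to $Z'=L'(R\Sigma)^T$ yields
$$|\langle\xi,(BV^T)\circ Z'\rangle|\le\|\xi\|\cdot\|\xi\|^{-1/2}\|B\|_F\cdot\sqrt\gamma\,\rho\le\sqrt{c_0}\,\rho^2 .$$

For $Z''=L''\Sigma R^T$ we have $\|Z''\|_F\le\nu$. The rows of $L''\Sigma^{1/2}$ have squared norms at most $a_i$, so (4) and (5) give $p^{-1}\|Z''_\Omega\|_F^2\le3\nu^2/2$. Also $p^{-1}\|(BV^T)_\Omega\|_F^2\le2\rho^2$. By the Cauchy–Schwarz inequality,
$$|\langle\xi,(BV^T)\circ Z''\rangle|\le(\sqrt3+1)\rho\nu\le3\rho\nu .$$

The term $UA^T$ is treated in the same way, by cutting $R$. Now (5) gives
$$p^{-1}\|\Delta_\Omega\|_F^2\ge(1-2c_0-4\sqrt{c_0})\rho^2-\nu^2/2-12\rho\nu .$$
We conclude with $12\rho\nu\le\rho^2/4+144\nu^2$. □

**Proof of Theorem 1.** Lemma 1 gives $\nu^2\le4\|\xi\|\|\Delta_\Omega\|_F^2+16c_0\|\Delta\|_F^2$. Inserting this in Lemma 2, we obtain
$$0.7\,\|\Delta\|_F^2\le(p^{-1}+580\|\xi\|)\,\|\Delta_\Omega\|_F^2 .\qquad\square$$

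**Proof of Corollary 1.** By Lemma 5(a), $\|\xi\|\lesssim\sqrt{n/p}$, so that $\gamma\|\xi\|\lesssim\mu r/\sqrt{np}$. By Lemma 5(b), for any fixed $i$ and $B$, with probability at least $1-n^{-10}$,
$$\Big\|\sum_j\xi_{ij}B_jB_j^T\Big\|\lesssim\|B\|\,\|B\|_{2,\infty}\sqrt{\frac{\log n}{p}}+\|B\|_{2,\infty}^2\frac{\log n}{p}. \tag{6}$$
The same holds for columns, and a union bound gives Assumption 2. Apply Theorem 1 with $\|(\hat X-M)_\Omega\|_F\le\delta+\|W_\Omega\|_F$. □

**Proof of Theorem 2.** The noise will create a spurious singular vector that is almost proportional to $u$ on the sampled entries of the last row. This forces a large error in that row. Put $m=\lfloor n/2\rfloor$ and $d=mp$, and let $1_S$ be the indicator vector of a set $S$. We take $u=m^{-1/2}1_{[m]}$. Note that $d\le1/p$.

*Step 1: the sample.* Let $J=\{j\le m:(n,j)\in\Omega\}$, $q=\lfloor d/8\rfloor$ and $t_0=C'\sqrt{d\log n}$, for a suitable absolute constant $C'$. The following properties hold with the required probability.

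1. In the block $[m]^2$, every row and column contains between $d-t_0$ and $d+t_0$ samples, and $\mathbf 1_\Omega-p\mathbf 1$ has norm at most $t_0$. Every full column contains at most $Cd$ samples.
2. We have $d/2\le|J|\le2d$, and every row $k\ne n$ has at most $\sqrt d$ samples in $J$.
3. There are disjoint sets $I_j\subset\{m+1,\dots,n-1\}$ of size $q$, for $j\in J$, and pairwise distinct columns $\pi(k)\in[m]\setminus J$, such that $(k,j)$ and $(k,\pi(k))$ lie in $\Omega$ whenever $k\in I_j$.

The first two follow from Chernoff's bound and Lemma 5(a). For the third, choose the sets $I_j$ and then the columns $\pi(k)$ greedily. Since $q|J|\le n/16$, each choice is made among at least $m/2$ unused indices whose relevant entries have not been examined. Each choice thus fails with probability at most $e^{-cd}$.

*Step 2: a subgradient at $M$.* Let $d'=d-4t_0$. For $S,T\subset[m]$, let $e(S,T)$ count the samples in $S\times T$. We claim that
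$$e(S,T)\ge d'(|S|+|T|-m).$$
By symmetry, assume $|S|\le|T|$ and $|S|+|T|>m$. Then $|T^c|\le\min(|S|,m/2)$, and property 1 gives
$$e(S,T)\ge|S|\Big(d-2t_0-\frac{d|T^c|}{m}\Big)\ge d'|S|\Big(1-\frac{|T^c|}{m}\Big)\ge d'(|S|-|T^c|).$$

By the max-flow min-cut theorem, there is a matrix $F$ supported on $\Omega\cap[m]^2$, with entries in $[0,1]$, whose rows and columns in this block sum to $d'$. On the block, $\mathbf 1_\Omega-F$ is non-negative with row and column sums at most $5t_0$, so its norm is at most $5t_0$. Thus $G_0=F/d'-uu^T$ satisfies
$$G_0u=G_0^Tu=0,\qquad\|G_0\|^2\lesssim(\log n)/d .$$

*Step 3: a second singular pair.* Split $J=J_+\cup J_-$ with $|J_-|=h=\lceil\sqrt{|J|}\,\rceil$. Set
$$g=1_{J_+}/|J_+|-1_{J_-}/h,\qquad\beta=|J_+|/h\asymp\sqrt d .$$
Choose $\omega\in(0,1)$ such that $\frac{\omega}{1-\omega}\cdot\frac q{q+1}=\beta-1$. Then $1/(1-\omega)\le2\beta$. For $j\in J_+$ and $k\in I_j$, let the $k$th row of $G_1$ be $\sqrt{\omega/(q+1)}\,(e_j-e_{\pi(k)})$. The other rows of $G_1$ are zero.

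The matrix $G_1^TG_1$ is $\omega/(q+1)$ times a direct sum of Laplacians of stars with $q$ leaves, so it has norm $\omega$. Decomposing $e_j$ along the constant vector and the top eigenvector of its star, we find
$$(I-G_1^TG_1)^{-1}e_j=\beta e_j-\frac{\beta-1}{q}\sum_{k\in I_j}e_{\pi(k)},\qquad j\in J_+ .$$
Hence $y^0=(I-G_1^TG_1)^{-1}g$ equals $\pm1/h$ on $J_\pm$, has modulus at most $1/(hq)$ on the leaves, and vanishes elsewhere. In particular $|y^0|\lesssim1$ and $g^Ty^0=2/h$.

Put $B=G_0^TG_0+G_1^TG_1$ and $y=(I-B)^{-1}g$. The vector $y$ is supported on $[m]$. Since $d\gtrsim\log^4n$, we have $I-B\succeq I/(4\beta)$ and
$$|y-y^0|\le4\beta\|G_0\|^2|y^0|\lesssim d^{-1/4}.$$
Also $g^Ty\ge g^Ty^0$ and $|g|\lesssim d^{-1/4}$, so $g^Ty\asymp d^{-1/2}$. Define
$$G'=G_0+G_1+(g^Ty)^{-1/2}e_ng^T,\qquad G=uu^T+G',\qquad x=G'y .$$
The three parts of $G'$ occupy disjoint rows, so $G'^TG'=B+gg^T/(g^Ty)$. Therefore $I-G'^TG'$ is positive semidefinite, with kernel spanned by $y$. The top singular value of $G'$ is thus one, it is simple, and $(x,y)$ is a corresponding singular pair.

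Moreover $G'u=G'^Tu=0$, so $x$ and $y$ are orthogonal to $u$. Finally, $G$ is supported on $\Omega$, and $\|G\|_F^2\le m/d'+2|J|+1\lesssim1/p$.

*Step 4: an error that is small on the sample.* We have $x_n=(g^Ty)^{1/2}\asymp d^{-1/4}$. Let
$$\Delta_0=xy^T-(x_n/h)\,e_n1_{[m]}^T .$$
Since $y\perp u$, the last row of $\Delta_0$ has norm at least
$$x_n\sqrt m/h\gtrsim\sqrt n\,d^{-3/4}. \tag{7}$$
The sampled part of this row has norm at most $x_n(2/\sqrt h+|y-y^0|)\lesssim d^{-1/2}$.

For the other rows, write $x-x_ne_n=G_1y^0+z$, where $z=G_1(y-y^0)+G_0y$ has norm $O(d^{-1/4})$. There are three contributions.

- The entries of $G_1y^0$ are $O(1/d)$, and each column has $O(d)$ samples. So the squared norm of $(G_1y^0)y^T$ on $\Omega$ is $O(1/d)$.
- We have $\|z(y-y^0)^T\|_F^2\lesssim1/d$.
- On the samples of a row $k\ne n$, the squared norm of $y^0$ is at most $\sqrt d/h^2+1/q\lesssim d^{-1/2}$. So the squared norm of $z(y^0)^T$ on $\Omega$ is $O(1/d)$.

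Altogether, $\|(\Delta_0)_\Omega\|_F\le\eta$ for some $\eta\asymp d^{-1/2}$.

*Step 5: the noise.* Let $\bar G=G/\|G\|_F$ and $\Delta_1=\Delta_0-2\eta\|G\|_F\,uu^T$. Then $\langle\bar G,\Delta_1\rangle\le-\eta$. Since $\|(uu^T)_\Omega\|_F^2\le2p$, we have $\|(\Delta_1)_\Omega\|_F\le C_1\eta$ for an absolute constant $C_1$. Put
$$\delta_1=C_1^2\eta,\qquad W_1=(\Delta_1)_\Omega+\delta_1\bar G .$$
Expanding the square shows that $\|W_1\|_F\le\delta_1$.

For $t>0$, take $W=tW_1$ and $\delta=t\delta_1$, and write any solution of (2) as $M+tD_t$. The matrices $D_t$ are bounded by Corollary 1. Let $D$ be a limit point as $t\to0$.

By [19], the directional derivative of the nuclear norm at $M$ is $\phi(D)=u^TDu+\|P_\perp DP_\perp\|_*$. Since $P_\perp\Delta_1P_\perp=xy^T$, we have $\phi(\Delta_1)=\langle G,\Delta_1\rangle$. The matrix $M+t\Delta_1$ is feasible, so convexity gives $\phi(D_t)\le(\|M+t\Delta_1\|_*-1)/t$. In the limit,
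$$\langle G,D\rangle\le\phi(D)\le\langle G,\Delta_1\rangle. \tag{8}$$
The constraint $\|D_\Omega-W_1\|_F\le\delta_1$ can be rewritten as
$$\|(D-\Delta_1)_\Omega\|_F^2\le2\delta_1\langle\bar G,D-\Delta_1\rangle .$$
Hence $D=\Delta_1$ on $\Omega$, and equality holds throughout (8). As the top singular value of $G'$ is simple, $P_\perp DP_\perp$ is a multiple of $xy^T$.

The last row of $D-\Delta_1$ is then of the form $\alpha u+\alpha'y$, and it vanishes on $J$. Taking the scalar product with $g$ gives $\alpha'=0$, and then $\alpha=0$. So $D$ has the same last row as $\Delta_0$. By (7),
$$\|D\|_F\gtrsim\sqrt n\,d^{-3/4}\asymp(np)^{1/4}\delta_1/\sqrt p .$$
This holds for every limit point of every choice of solutions, which proves the theorem. □

We now prepare the proof of Theorem 3. We control singular vectors through powers of the perturbation, as Jain and Netrapalli [9] do. We remove the dependence on the sample by a leave-one-out argument, as in [7; 8].

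Rescale so that $\lambda=p$. Set $H=W_\Omega/p$ and $\bar\gamma=(\mu r+\log n)/n$. Fix a small absolute constant $\epsilon>0$. The constants below do not depend on $\epsilon$. If the constants in the hypotheses of Theorem 3 are large enough, then
$$\sigma\sqrt{n/p}\le\epsilon,\qquad\bar\gamma\log n\le\epsilon^2p .$$
By Lemma 5 and (6), with probability $1-O(n^{-9})$ we also have $\|H\|\le\epsilon$ and $\bar\gamma\|\xi\|\le\epsilon$, and the two maxima in Assumption 2 are at most $\epsilon$. The deterministic estimates below are made on this event.

From now on, each $n\times n$ matrix $B$ is replaced by its symmetric dilation $\left(\begin{smallmatrix}0&B\\B^T&0\end{smallmatrix}\right)$. The set $\Omega$ is symmetrized accordingly, and $U$ stands for $\mathrm{diag}(U,V)$. Let $S$ denote soft thresholding of the eigenvalues at level one.

To a symmetric matrix $E$ with $\|E\|\le1/10$ we associate
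$$X=S(M+E),\qquad K=[\,U,\ 2EU,\ (2E)^2U,\ \dots],$$
and an orthonormal basis $\hat U$ of eigenvectors of $M+E$ for the eigenvalues of modulus at least one. Let $K^+$ be $K$ with its first block set to zero. Then $\|K^+\|\le3\|E\|$, $\|K\|\le2$ and $\|K\|_F^2\le3r$. Primes denote the same objects built from $E'$ or $E''$.

**Lemma 3.** *(i) We have $\|X-M\|\le1.1$, $\hat U=KO$ with $\|O\|\le2$, and $X-M=K\Gamma K^T$ with $\|\Gamma\|\le C$.*

*(ii) We have $\|K-K'\|_F+\|X-X'\|_F\le C\|(E-E')K'\|_F$.*

*Proof.* (i) The first bound holds because $\|X-M-E\|\le1$. Write $(M+E)\hat U=\hat U\Lambda$. Then
$$\hat U=\sum_{k\ge0}E^kM\hat U\Lambda^{-k-1}.$$
The matrix $M\hat U\Lambda^{-1}=\hat U-E\hat U\Lambda^{-1}$ has norm at most $1.1$, and its columns lie in the range of $U$. This gives $O$.

Let $\Delta=X-M$. The matrices $U$, $\hat U$, $E\hat U$ and $\Delta\hat U=E\hat U-\hat U\,\mathrm{sign}(\Lambda)$ are each equal to $K$ times a matrix of bounded norm. So are their images under $P_\perp=I-UU^T$. Moreover $P_\perp\Delta=P_\perp X=(P_\perp\Delta\hat U)\hat U^T$. Each term of
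$$\Delta=P\Delta P+P_\perp\Delta+\Delta P_\perp-P_\perp\Delta P_\perp$$
therefore has the required form.

(ii) The $k$th block of $K-K'$ is $2\sum_{l<k}(2E)^{k-1-l}(E-E')(2E')^lU$. Young's inequality gives $\|K-K'\|_F\le3\|(E-E')K'\|_F$.

Let $f$ and $f'$ be eigenvectors of $M+E$ and $M+E'$. Soft thresholding is $1$-Lipschitz, so $|f^T(X-X')f'|\le|f^T(E-E')f'|$. The left side vanishes when both eigenvalues have modulus less than one. Hence
$$\|X-X'\|_F\le\|(E-E')\hat U\|_F+\|(E-E')\hat U'\|_F .$$
Now use (i) and the bound on $K-K'$. □

For a matrix $B$ with $2n$ rows, let $B^{[i]}$ consist of the rows $p^{-1/2}B_j$ with $(i,j)\in\Omega$. Put $N(B)=\max_i\|B^{[i]}\|$. Note that $N(B)\le p^{-1/2}\|B\|_F$ and $N(U)\le2$. We call $E$ *regular* if
$$\|E\|\le\sqrt\epsilon,\qquad\|K\|_{2,\infty}\le2\sqrt{\bar\gamma},\qquad N(K^+)\le\sqrt\epsilon .$$
For regular $E$, Lemma 3(i) and (4) give
$$\|\xi\circ(X-M)\|\le C\epsilon,\qquad\|X-M\|_{2,\infty}\le C\sqrt{\bar\gamma},\qquad\|X-M\|_\infty\le C\bar\gamma. \tag{9}$$

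**Lemma 4.** *Let $E$ and $E'$ be regular, and let $\|E''\|\le\sqrt\epsilon$. Suppose that $(I-\hat U\hat U^T)D(I-\hat U'\hat U'^T)=0$, as is the case for $D=X-X'$. Then*
$$\|(\xi\circ D)K''\|_F\le C\Big(\sqrt\epsilon+\epsilon\,\bar\gamma^{-1/2}\|K''\|_{2,\infty}+N(K''^+)\Big)\|D\|_F .$$

*Proof.* By Lemma 3(i), $D=KA^T+BK'^T$ with $\|A\|_F,\|B\|_F\le2\|D\|_F$. We bound $\langle\xi,D\circ(FK''^T)\rangle$ for $\|F\|_F=1$.

By (4), the part $KA^T$ contributes at most $2\sqrt{\bar\gamma}\,\|\xi\|\|K''\|_{2,\infty}\|A\|_F$. The part $BK'^T$ contributes at most
$$\|B\|_F\,\max_i\Big\|\sum_j\xi_{ij}K_j'K_j''^T\Big\| .$$
Separate the block $U$ from the other blocks in $K'$ and $K''$. The term involving $U$ twice is at most $\epsilon$. For the remaining terms, use
$$\Big\|\sum_j\xi_{ij}Z_jZ_j'^T\Big\|\le N(Z)N(Z')+\|Z\|\|Z'\| .$$
Their sum is at most $C(\sqrt\epsilon+N(K''^+))$. □

**Proof of Theorem 3.** Starting from $X_{-1}=M$, define
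$$E_t=H-\xi\circ(X_{t-1}-M),\qquad X_t=S(M+E_t).$$
For $l\le2n$, define $E_t^l$ and $X_t^l$ in the same way, after setting row $l$ and column $l$ of $H$ and $\xi$ to zero.

*Step 1: regularity.* We prove by induction on $t\le n$ that $E_t$ and all the $E_t^l$ are regular, and that $\|X_t-X_t^l\|_F\le\sqrt{\bar\gamma}$.

The bounds (9) hold at time $t-1$, trivially so if $t=0$. Hence $E_t$ and $E_t^l$ have norm at most $C\epsilon$. Let $K$ and $K^l$ be the associated matrices. Put $\Delta^l=X_{t-1}^l-M$, and let $\alpha=\bar\gamma^{-1/2}\max_l\|K^l\|_{2,\infty}$.

The matrices $K^l$ and $\Delta^l$ are independent of row $l$ of $\Omega$ and $W$. (We set $K^l=0$ when $\|E_t^l\|>1/10$, so that it is always defined.) Condition on the entries outside row and column $l$. With probability $1-O(n^{-10})$,
$$\|(K^{l+})^{[l]}\|\le C\epsilon(1+\alpha),\qquad \Big|\sum_jH_{lj}K^l_j\Big|+\Big|\sum_j\xi_{lj}\Delta^l_{lj}K^l_j\Big|\le C\epsilon(1+\alpha)\sqrt{\bar\gamma}. \tag{10}$$

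Indeed, the first bound follows from (6). Lemma 5(b) also gives $\|(K^l)^{[l]}\|\le C(1+\alpha)$ and $\|(K^l)^{[l]}\|_F\le C(\sqrt r+\alpha)$. Gaussian concentration then bounds the sum involving $H$ by $C\sigma(1+\alpha)\sqrt{(r+\log n)/p}$. By Lemma 5(b), the last sum is at most
$$C\|K^l\|_{2,\infty}\Big(\|\Delta^l\|_{2,\infty}\sqrt{(\log n)/p}+\|\Delta^l\|_\infty(\log n)/p\Big),$$
and we apply (9). The infinite number of columns of $K^l$ is harmless, since its rows span at most $2n$ dimensions.

Let
$$\theta=\bar\gamma^{-1/2}\max_l\|(E_t-E_t^l)K^l\|_F .$$
By Lemma 3(ii), the matrices $K,K^1,\dots,K^{2n}$ lie within Frobenius distance $C\theta\sqrt{\bar\gamma}$ of one another. Row $i$ of $E_t^i$ vanishes, so row $i$ of $K^i$ has norm $|U_i|\le\sqrt{\bar\gamma}$. Let $\tilde K$ be any of these matrices. Comparing it with $K^i$ for each $i$, and using (10), we get
$$\|\tilde K\|_{2,\infty}\le(1+C\theta)\sqrt{\bar\gamma},\qquad N(\tilde K^+)\le C\epsilon(1+\theta). \tag{11}$$

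Next,
$$E_t-E_t^l=-\xi\circ(X_{t-1}-X_{t-1}^l)+e_lz^T+ze_l^T,$$
where $z$ is column $l$ of $H-\xi\circ\Delta^l$, so that $|z|\le C\epsilon$. Multiply this identity by $K^l$. Bound the three terms respectively by Lemma 4, by (10), and by $|K^l_l|\le\sqrt{\bar\gamma}$. Together with (11), this gives $\theta\le C\sqrt\epsilon\,(1+\theta)$.

For $\epsilon$ small, it follows that $\theta\le C\sqrt\epsilon$. Thus $\|X_t-X_t^l\|_F\le\sqrt{\bar\gamma}$, and $E_t$ and all the $E_t^l$ satisfy
$$\|E\|\le C\epsilon,\qquad\|K\|_{2,\infty}\le\tfrac32\sqrt{\bar\gamma},\qquad N(K^+)\le C\epsilon. \tag{12}$$
This closes the induction. The total probability of failure is $O(n^{-8})$.

*Step 2: convergence.* If $E_{t-1}$ and $E_t$ are regular, Lemmas 3(ii) and 4 give
$$\|X_{t+1}-X_t\|_F\le\tfrac12\|X_t-X_{t-1}\|_F .$$
Also $\|X_1-X_0\|_F\le C\sqrt n$. For $t>n$, as long as the earlier iterates are regular, we thus have $\|E_t-E_n\|_F\le Cp^{-1}\sqrt n\,2^{-n}$. By Lemma 3(ii) and the margin in (12), $E_t$ is then regular too.

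Hence $E_t$ converges to a regular matrix $E$. The matrix $X=S(M+E)$ satisfies $E=H-\xi\circ(X-M)$. It follows that
$$G\triangleq M+E-X=p^{-1}(Y-X_\Omega)$$
is a subgradient of the nuclear norm at $X$. This is the optimality condition for (3).

*Step 3: uniqueness and bounds.* The loss in (3) is strictly convex in $X_\Omega$. Any other solution $\tilde X$ therefore agrees with $X$ on $\Omega$ and has the same subgradient $G$. Its range lies in the eigenspaces of $G$ for the eigenvalues $\pm1$, which are spanned by $\hat U$.

So $D=\tilde X-X$ satisfies $D=D\hat U\hat U^T$ and $\xi\circ D=-D$. Lemmas 3(i) and 4 give
$$\|D\|_F=\|D\hat U\|_F\le2\|(\xi\circ D)K\|_F\le C\sqrt\epsilon\,\|D\|_F,$$
and thus $D=0$.

Return to the original $n\times n$ matrices. Since $\|E\|<1$, at most $r$ singular values of $M+E$ exceed one, so $X$ has rank at most $r$. The error bounds follow from Lemma 3(i), from $\mathrm{rank}(X-M)\le2r$ and from (9), after multiplying by $\lambda/p$. The last assertion of the theorem follows from Weyl's inequality. □

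We close with the probabilistic results used above. The first bound in (a) follows from Theorem 5.2 of [15]. The second follows from Corollary 3.9 of [1], applied conditionally on $\Omega$. Part (b) follows from Theorem 1.6 of [18].

**Lemma 5.** *Each of the following bounds holds with probability at least $1-n^{-10}$.*

*(a) Under Assumption 3 with $np\ge\log n$, we have $\|\mathbf 1_\Omega-p\mathbf 1\|\le C\sqrt{np}$. If Assumption 4 also holds, then $\|W_\Omega\|\le C\sigma\sqrt{np}$.*

*(b) Let $Z_k$ be independent centered random matrices with at most $2n$ rows and columns. Suppose that $\|Z_k\|\le b$, and that $\sum_k\mathbb E Z_kZ_k^T$ and $\sum_k\mathbb E Z_k^TZ_k$ have norm at most $v$. Then $\|\sum_kZ_k\|\le C(\sqrt{v\log n}+b\log n)$.*

## References

[1] Bandeira, A.S. and van Handel, R. (2016). Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.* **44**.

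[2] Bhojanapalli, S. and Jain, P. (2014). Universal matrix completion. *Proc. ICML*.

[3] Candès, E.J. and Plan, Y. (2010). Matrix completion with noise. *Proc. IEEE* **98**.

[4] Candès, E.J. and Recht, B. (2009). Exact matrix completion via convex optimization. *Found. Comput. Math.* **9**.

[5] Chen, J. and Li, X. (2019). Model-free nonconvex matrix completion: local minima analysis and applications in memory-efficient kernel PCA. *J. Mach. Learn. Res.* **20**.

[6] Chen, Y. (2015). Incoherence-optimal matrix completion. *IEEE Trans. Inform. Theory* **61**.

[7] Chen, Y., Chi, Y., Fan, J., Ma, C. and Yan, Y. (2020). Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.* **30**.

[8] Ding, L. and Chen, Y. (2020). Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inform. Theory* **66**.

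[9] Jain, P. and Netrapalli, P. (2015). Fast exact matrix completion with finite samples. *Proc. COLT*.

[10] Kelner, J.A., Li, J., Liu, A., Sidford, A. and Tian, K. (2023). Matrix completion in almost-verification time. *Proc. FOCS*.

[11] Keshavan, R.H., Montanari, A. and Oh, S. (2010). Matrix completion from noisy entries. *J. Mach. Learn. Res.* **11**.

[12] Klopp, O. (2014). Noisy low-rank matrix completion with general sampling distribution. *Bernoulli* **20**.

[13] Koltchinskii, V., Lounici, K. and Tsybakov, A.B. (2011). Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. *Ann. Statist.* **39**.

[14] Krahmer, F. and Stöger, D. (2021). On the convex geometry of blind deconvolution and matrix completion. *Comm. Pure Appl. Math.* **74**.

[15] Lei, J. and Rinaldo, A. (2015). Consistency of spectral clustering in stochastic block models. *Ann. Statist.* **43**.

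[16] Lounici, K. (2008). Sup-norm convergence rate and sign concentration property of Lasso and Dantzig estimators. *Electron. J. Stat.* **2**.

[17] Negahban, S. and Wainwright, M.J. (2012). Restricted strong convexity and weighted matrix completion: optimal bounds with noise. *J. Mach. Learn. Res.* **13**.

[18] Tropp, J.A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* **12**.

[19] Watson, G.A. (1992). Characterization of the subdifferential of some matrix norms. *Linear Algebra Appl.* **170**.
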